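# Thermodynamics and weak cosmic censorship conjecture of the torus-like black hole with a dynamical pressure and full backreaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from the constraint equations instead of the motion of a test particle, we study the laws of thermodynamics and the weak cosmic censorship conjecture for the torus-like black hole when its mass, charge and pressure change by finite amounts. We work on maximal slices and assume no symmetry. The pressure is a field, and the walls across which it changes carry tension. Suppose that this tension is at least $\sqrt{3/2}$ times the Coleman–De Luccia value and that the remaining matter has charge-to-mass ratio at most $\sqrt2$. We prove that the total mass, total charge and asymptotic pressure then always belong to a black hole, whose entropy is at least that of the initial horizon. Both constants are optimal. In particular, there is a range of tensions in which the vacuum is stable while both conclusions fail. The threshold depends on the topology of the horizon.

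**Keywords:** Black hole; Thermodynamics; Extended phase space; Weak cosmic censorship conjecture; Penrose inequality

## 1. Introduction

A black hole has a temperature, and an entropy proportional to the area of its horizon [1]. This description presupposes that the horizon survives physical processes, as the weak cosmic censorship conjecture asserts. One standard test adds matter to a black hole and asks whether the new conserved quantities still describe a black hole [2]. Another asks whether that black hole has at least the initial area, as the second law requires. The second test is the Penrose inequality [3, 4].

In the normal phase space the cosmological constant is fixed. In the extended phase space it is a pressure $P=-\Lambda/8\pi$, and the mass is an enthalpy [5]. To change $P$ physically one needs a membrane [6] or a scalar field, and the wall between two pressures has a tension $\sigma$. Write $\Lambda=-3w^2$. The vacuum is stable against such walls when $\sigma$ is at least the Coleman–De Luccia value $\sigma_{\rm CDL}=|\Delta w|/4\pi$ [7].

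Following Gwak [8], Han, Zeng and Hong [9] studied the absorption of a test particle by the torus-like black hole. They concluded that the first law and the conjecture hold in both phase spaces, that the second law fails in the extended one, and that the topology plays no role. Hu, Ong and Page [10] traced such failures of the second law to identifying the particle's energy with the change of internal energy rather than enthalpy. They left aside the energy needed to raise the pressure. The second-order method of Sorce and Wald [11] was later applied to spherical perturbations with variable $\Lambda$ [12], and to toroidal horizons with fixed $\Lambda$ [13].

Less is known beyond perturbation theory. For toroidal infinity there are a non-sharp Penrose-type inequality [14] and sharp results for graphs [15] and static black holes [16]. The spinorial mass–charge inequalities do not detect the charge in this topology [17]. For spherical infinity, the neutral Penrose inequality under the dominant energy condition has recently been announced [18]. When the vacuum energy varies, that inequality can fail [19]. Engelhardt and Nally [20] proved it for neutral, spherically symmetric data under the superpotential condition that ensures vacuum stability [21].

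In this paper we prove the sharp charged inequality for the torus-like black hole with a pressure that varies in space, without symmetry or smallness assumptions. We find that vacuum stability is not sufficient, and that the optimal condition is $\sigma\ge\sqrt{3/2}\,\sigma_{\rm CDL}$. The proof uses the level set formula of Stern and of Hirsch, Kazaras and Khuri [22, 23], together with a comparison with a model solution in the spirit of [24]. The new ingredients are an elliptic equation built from the lapse of the charged black hole, and the recovery of the horizon area from the level sets of the gradient of its solution.

Section 2 states the result and derives the basic local inequality. Section 3 evaluates that inequality in the normal phase space. Section 4 proves the result in the extended phase space. Section 5 shows that the constants cannot be lowered, and Section 6 contains our conclusions.

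## 2. Charged matter and a dynamical pressure outside the torus-like black hole

The torus-like black hole [25] is

$$ds^2=-G\,dt^2+G^{-1}dr^2+r^2\hat g,\qquad G(r)=w^2r^2-\frac{2m}{r}+\frac{q^2}{r^2},\tag{1}$$

where $\hat g$ is a flat metric of area $4\pi^2$ on $T^2$. In the normalization of [9],

$$M=\pi m,\qquad Q=\frac{\sqrt\pi}{2}\,q,\qquad P=\frac{3w^2}{8\pi}.\tag{2}$$

We describe the black hole and everything that is to be thrown into it by initial data on $\Sigma=[r_b,\infty)\times T^2$. The data consist of a smooth metric $g$ with scalar curvature $R$, a smooth electric field $E$, and a smooth function $w>0$ giving the local pressure. Mean curvatures $H$ are taken with respect to the normal $\nu$ pointing towards infinity.

We assume $H\le0$ on $\partial\Sigma$. This holds, for example, on any slice bounded by the bifurcation torus of the initial black hole. Let $A$ be the infimum of the areas of the surfaces that separate $\partial\Sigma$ from infinity, and put $S=A/4$. Then $A>0$, because these surfaces project onto $T^2$. If $\partial\Sigma$ is an outermost minimal surface, $A$ is its area.

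At infinity we assume

$$|g-g_0|+|\nabla^{g_0}(g-g_0)|=O(r^{-3}),\qquad |E|=O(r^{-2}),\qquad w=w_\infty+o(r^{-3}),\tag{3}$$

where $g_0=dr^2/(w_\infty r)^2+r^2\hat g$. We also assume that the following limits over the coordinate tori $\Sigma_r$ exist:

$$m=\lim_{r\to\infty}\frac{w_\infty}{8\pi^2}\int_{\Sigma_r}r\,(2w_\infty-H),\qquad q=\lim_{r\to\infty}\frac1{4\pi^2}\int_{\Sigma_r}E\cdot\nu .\tag{4}$$

Through Eq. (2), the numbers $m,q,w_\infty$ define the total mass $M$, the total charge $Q$ and the final pressure $P$.

Our energy condition is

$$R+6w^2-2|E|^2\ \ge\ 2\sqrt6\,|\nabla w|+2\sqrt2\,|\mathrm{div}E| .\tag{5}$$

On a maximal slice the constraints give $R+6w^2-2|E|^2\ge16\pi\mu$ and $\mathrm{div}E=4\pi\rho_e$. Here $\mu$ is the energy density of the walls and the matter, and $\rho_e$ is the charge density. Hence Eq. (5) holds whenever

$$\mu\ \ge\ \sqrt{\frac32}\,\frac{|\nabla w|}{4\pi}+\frac{|\rho_e|}{\sqrt2}.\tag{6}$$

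Integrated across a wall, the first term is $\sqrt{3/2}\,\sigma_{\rm CDL}$.

**Main result.** *For all such data the following statements hold.*

*(i) Every non-extremal torus-like black hole with the same $Q$ and $P$, and with mass $M_0$, temperature $T_0$ and entropy $S_0$, satisfies*

$$M-M_0\ \ge\ T_0\,(S-S_0).\tag{7}$$

*(ii) The function $G$ determined by $M,Q,P$ has a positive zero. In particular,*

$$M\ \ge\ M_{\rm ext}=\tfrac83\,(2\pi^2P)^{1/4}|Q|^{3/2}.\tag{8}$$

*(iii) Its largest zero $r_h$ satisfies*

$$\pi^2r_h^2\ \ge\ S .\tag{9}$$

*Equality in Eq. (9) holds for the non-extremal solutions (1). If either constant in Eq. (5) is lowered, there are data violating (ii), and there are data satisfying (ii) but violating (iii).*

From now on we choose the unit of length so that $w_\infty=1$, and the sign of $E$ so that $q\ge0$. We write $\delta=\max(w-1,0)$.

We use one known integral formula. Let $D$ be a compact oriented three-manifold with boundary $\partial_-\cup\partial_+$. Let $u\in C^{2,\alpha}(D)$ equal constants $c_-<c_+$ on $\partial_\mp$, and suppose that $\Delta u=\lambda N$, where $N=|\nabla u|$ and $\lambda$ is Lipschitz. Then the critical set of $u$ has measure zero, and

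$$\int_D\left(\frac{|\nabla^2u|^2-(\Delta u)^2}{N}+RN\right)\le 2\int_{\partial_-}HN-2\int_{\partial_+}HN+4\pi\int_{c_-}^{c_+}\chi(\{u=c\})\,dc .\tag{10}$$

Here $H$ refers to $\nu=\nabla u/N$ and $\chi$ is the Euler characteristic. This is the lemma in Section 3.2 of [23] with $f=-\lambda/3$, after the term $\langle\nabla f,\nabla u\rangle$ has been integrated by parts.

When $D$ is $T^2$ times an interval, the last term in Eq. (10) is non-positive. Indeed, the maximum principle prevents a component of a regular level set from bounding a region. Each component therefore separates $\partial_-$ from $\partial_+$, projects onto $T^2$ with degree $\pm1$, and is not a sphere.

Now let $b=\tilde b(N)+2\sqrt6\,\delta N$, where $\tilde b$ will be chosen later. Let $\Psi(N)$ satisfy $\Psi(0)=0$ and $0\le\Psi'\le1/\sqrt2$. Define

$$I=\frac{|\nabla^2u|^2-(\Delta u)^2}{N}+RN+\mathrm{div}\,(b\,\nu-4\Psi E).\tag{11}$$

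Put $F=\Delta u$, $p=\nu\cdot\nabla N$ and $a=\Psi'^2$, and let $\nabla^{\parallel}$ be the gradient along the level sets. These have mean curvature $(F-p)/N$, so

$$|\nabla^2u|^2\ge p^2+2|\nabla^\parallel N|^2+\tfrac12(F-p)^2,\qquad \mathrm{div}(b\nu)=\frac{b\,(F-p)}{N}+p\,\partial_Nb+2\sqrt6\,N\,\nu\cdot\nabla\delta .$$

We substitute Eq. (5) for $R$. Its wall term absorbs $2\sqrt6\,N\nu\cdot\nabla\delta$. Its charge term absorbs $-4\Psi\,\mathrm{div}E$, because $\Psi\le N/\sqrt2$. The remaining electric terms obey

$$2N|E|^2-4\Psi'\,\nabla N\cdot E\ \ge\ -\frac{2a|\nabla N|^2}{N}.$$

Using $w\le1+\delta$, we obtain almost everywhere

$$NI\ \ge\ \left(\tfrac32-2a\right)p^2+(2-2a)|\nabla^\parallel N|^2-(F+b-N\partial_Nb)\,p+bF-\tfrac12F^2-6(1+\delta)^2N^2 .\tag{12}$$

This inequality takes the place of the energy–momentum relation of the test particle.

## 3. Thermodynamics of the torus-like black hole in the normal phase space

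A solution (1) with horizon radius $r_0$ has

$$T=\frac{G'(r_0)}{4\pi},\qquad S=\pi^2r_0^2,\qquad \Phi=\frac{4Q}{r_0},\qquad V=\frac{4\pi^2r_0^3}{3}.$$

Differentiating $G(r_0)=0$ gives the first law along this family,

$$dM=T\,dS+\Phi\,dQ+V\,dP .\tag{13}$$

To compare general data with the family, fix a non-extremal member with $w=1$ and charge parameter $q$. Thus

$$3r_0^4>q^2,\qquad 2m_0=r_0^3+\frac{q^2}{r_0},\qquad 2\kappa=G_0'(r_0)=3r_0-\frac{q^2}{r_0^3}>0,$$

where $G_0$ is its metric function. Call its radial coordinate $\rho\ge r_0$, and set

$$N=\sqrt{G_0},\qquad h=\frac N\rho,\qquad e=\frac q{\rho^2},\qquad p_0=\frac12G_0'(\rho).$$

Since $\rho G_0$ increases for $\rho\ge r_0$, we have $h>0$ outside the horizon. Since $2m_0\ge q^2/\rho$, we have $h\le1$. Direct differentiation gives

$$\frac{2p_0}{\rho}=3-e^2-h^2 .\tag{14}$$

Let $s$ be the proper radial distance. Then $de/ds=-2he$ and $dh/ds=(3-e^2-3h^2)/2$. The combination $\Theta=e+\sqrt2\,h$ therefore satisfies

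$$\sqrt2\,\frac{d\Theta}{ds}=3-\Theta^2-h^2 .$$

At the horizon $\Theta<\sqrt3$. At a first point with $\Theta=\sqrt3$ the right side would be negative, which is impossible. Hence $\Theta<\sqrt3$ everywhere. With Eq. (14), this yields

$$\frac{p_0}{N}=\frac{3-e^2-h^2}{2h}\ge\sqrt2\,e+\frac h2,\qquad \frac{p_0}{N}+2h\ge\frac{3-(\sqrt3-\sqrt2h)^2+3h^2}{2h}=\sqrt6+\frac h2 .\tag{15}$$

In particular $p_0>0$, so $\rho$ is a smooth function of $N\in[0,\infty)$, with $d/dN=(N/p_0)\,d/d\rho$. We define three functions of $N$:

$$b_0=2p_0+2Nh=4\rho-\frac{2m_0}{\rho^2},\qquad F_0=p_0+2Nh,\qquad \Psi_0=\frac q{r_0}-\frac q\rho .\tag{16}$$

Since $\Psi_0'=eN/p_0$, Eq. (15) gives

$$a=\Psi_0'^2\le\tfrac12,\qquad F_0\ge\sqrt6\,N .\tag{17}$$

These two bounds are the origin of the constants in Eq. (5).

From $p_0/\rho=1+m_0/\rho^3-e^2$ we find $b_0'=4h+4ap_0/N$. Thus $b_0$ increases from $b_0(0)=2\kappa$. Using this derivative, and Eq. (14) in the form $2p_0h=N(3-e^2-h^2)$, we obtain

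$$F_0+b_0-Nb_0'=(3-4a)\,p_0,\qquad b_0F_0-\tfrac12F_0^2-6N^2=\left(\tfrac32-2a\right)p_0^2 .\tag{18}$$

For large $N$,

$$b_0=4N+\frac{2m_0}{N^2}+O(N^{-3}),\qquad F_0=3N+O(N^{-3}),\qquad \Psi_0=\frac q{r_0}+O(N^{-1}).\tag{19}$$

In the normal phase space $\delta=0$. If $\Delta u=F_0(|\nabla u|)$ and we take $b=b_0$ and $\Psi=\Psi_0$, then Eqs. (12) and (18) give

$$NI\ \ge\ \left(\tfrac32-2a\right)(p-p_0)^2\ \ge\ 0 .$$

This is the local form of the second law. We integrate it in the next section, which includes constant pressure as a special case.

## 4. Thermodynamics and weak cosmic censorship conjecture in the extended phase space

We now let the pressure vary. We must also modify $F_0$ near $N=0$, because $F_0(0)>0$ would allow $u$ to have interior minima.

Fix a small $\eta>0$. Let $\tilde b$ and $\tilde F$ be the continuous functions that equal $b_0$ and $F_0$ for $N\ge\eta$ and are proportional to $N$ for $N\le\eta$. We choose

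$$b=\tilde b+2\sqrt6\,\delta N,\qquad F=\tilde F+\sqrt6\,\delta N,\qquad \Psi=\max\big(\Psi_0(N)-\Psi_0(\eta),\,0\big).\tag{20}$$

The ratio $F/N$ is bounded, locally Lipschitz and at least $\sqrt6$. Suppose that $\Delta u=F$.

Where $N\ge\eta$, put $y=p-p_0$. Using Eq. (18) and $b_0=F_0+p_0$ in Eq. (12), we find

$$\begin{aligned}NI&\ge\left(\tfrac32-2a\right)y^2-\sqrt6\,\delta Ny+3\delta^2N^2+2\sqrt6\,\delta N\,(F_0-\sqrt6N)\\&\ge\tfrac12\big(y-\sqrt6\,\delta N\big)^2+2\sqrt6\,\delta N\,(F_0-\sqrt6N)\ \ge\ 0 .\end{aligned}\tag{21}$$

The second line uses both bounds in Eq. (17).

Where $N<\eta$, we have $a=0$, $b=\beta N$ and $F=(\beta/2+h_\eta)N$. Here $\beta=b_0(\eta)/\eta+2\sqrt6\,\delta$, and $h_\eta\le1$ is the value of $h$ at $N=\eta$. Let $\bar w=\sup(1+\delta)$, and take $\eta$ so small that $b_0(\eta)/\eta\ge C_0=6\bar w+1$. Then Eq. (12) gives

$$\begin{aligned}NI&\ge\tfrac32|\nabla N|^2+\tfrac38(\beta^2-16\bar w^2)N^2-\left(\tfrac\beta2+1\right)N|\nabla N|\\&\ge\left[\tfrac32(\beta-4\bar w)-\tfrac\beta2-1\right]N|\nabla N|=(\beta-C_0)\,N|\nabla N| .\end{aligned}$$

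With $\zeta=\min(N/\eta,1)$, the two cases combine into

$$I\ \ge\ \big(b_0(\eta)-C_0\eta\big)\,|\nabla\zeta| .\tag{22}$$

As in the Modica–Mortola argument [26], the right side will be converted into an area.

*The inner boundary.* We have no control of the local electric flux through $\partial\Sigma$. We therefore double the data and smooth the corner, as in [27].

Choose $r_*$ so large that $H\ge\sqrt2|E|$ on $\Sigma_{r_*}$, and glue a mirror copy of $\{r\le r_*\}$ to $\Sigma$ along $\partial\Sigma$. On the copy, $w$ is the mirror image of $w$, and $E$ is minus the mirror image of $E$. The new inner boundary $\partial'$ has

$$H\le-\sqrt2\,|E| .\tag{23}$$

Near $\partial\Sigma$ write $g=dt^2+\gamma_t$ and $E=E^t\partial_t+E^\parallel$, where $t$ is the distance to $\partial\Sigma$. Take a smooth, even, positive function $\tau(t)$ with $\tau=|t|$ for $|t|\ge\epsilon$ and $0\le\tau''\le C/\epsilon$. In the collar $|t|\le\epsilon$ we use the smooth data

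$$dt^2+\gamma_{\tau(t)},\qquad w(\tau(t),\cdot),\qquad E^t(\tau(t),\cdot)\,\partial_t+\tau'E^\parallel(\tau(t),\cdot).$$

Their scalar curvature is $-2\tau''H(\tau)+O(1)$, where $H(\tau)$ is the mean curvature of the surface at distance $\tau$ in the original metric. Since $H(0)\le0$, we have $H(\tau)\le C\epsilon$, so the scalar curvature is bounded below uniformly in $\epsilon$. The other terms in Eq. (5) are uniformly bounded. Thus Eq. (22) holds outside the collar, and it holds inside after subtracting $CN$ from its right side, with $C$ independent of $\epsilon$.

*The function $u$.* For large $L$ set $\epsilon=L^{-3}$, and let $D_L$ be the region between $\partial'$ and $\Sigma_L$. We solve

$$\Delta u=F\ \text{ in }D_L,\qquad u|_{\partial'}=0,\qquad u|_{\Sigma_L}=L .\tag{24}$$

Since $|F|\le C|\nabla u|$, the maximum principle gives $0\le u\le L$. The $W^{2,p}$ estimates and interpolation then give an a priori $C^{1,\alpha}$ bound. The same bounds hold when $F$ and the boundary values are multiplied by a constant in $[0,1]$. The Leray–Schauder theorem and Schauder estimates therefore produce a solution $u\in C^{2,\alpha}$ [28]. The function $F/N$ is Lipschitz on $D_L$, so Eq. (10) applies.

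We claim that, for fixed $\eta$ and uniformly on $\Sigma_L$,

$$N=L\,(1+o(1))\qquad\text{as }L\to\infty .\tag{25}$$

In the metric $g_0$, an increasing function $v(r)$ has $\Delta v=r^2v''+3rv'$ and $|\nabla v|=rv'$. By Eqs. (3) and (19), there is an $r_1>r_*$ such that on $r\ge r_1$:

- for $\frac12\le k\le2$, the function $k(r+1/r)$ is a strict subsolution of $\Delta v=F$, and $k(r-1/r)$ is a strict supersolution;
- for every $k>0$, the function $kr^{1/4}$ is a strict supersolution, because $9/4<\sqrt6\le F/N$.

Constants may be added to these barriers. Let $u_1$ and $u_2$ be the maxima of $u$ on $\Sigma_{r_1}$ and $\Sigma_{2r_1}$.

The function $u$ is subharmonic and vanishes on $\partial'$. Comparison with the harmonic function equal to $0$ on $\partial'$ and $1$ on $\Sigma_{2r_1}$ gives $u_1\le\vartheta u_2$ with $\vartheta<1$. The smoothed metrics are uniformly equivalent, so Harnack's inequality allows $\vartheta$ to be chosen independent of $L$. The barrier $kr^{1/4}$ gives $u_2\le u_1+CL^{3/4}$. Hence $u_1=O(L^{3/4})$.

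Now normalize the subsolution to equal $0$ at $r_1$, the supersolution $k(r-1/r)$ to equal $u_1$ there, and both to equal $L$ at $r=L$. Both slopes $k$ tend to $1$. The two barriers enclose $u$ and touch it on $\Sigma_L$, which proves Eq. (25).

Caccioppoli's inequality for the subharmonic function $0\le u\le L$ bounds $\int N^2$ over the collar by $CL^2$. The collar error is therefore at most $CL\epsilon^{1/2}$, which tends to zero.

*The finite form of the first law.* The vector field $b\nu-4\Psi E$ is Lipschitz. Adding the integral of its divergence to Eq. (10) gives

$$\int_{\Sigma_L}\big(b-2HN-4\Psi E\cdot\nu\big)\ \ge\ \int_{\partial'}\big(b-2HN-4\Psi E\cdot\nu\big)+\int_{D_L}I .\tag{26}$$

By Eq. (23) and $\Psi\le N/\sqrt2$, the integrand on $\partial'$ is at least $b$, and $b\ge b_0(\eta)\zeta$. With Eq. (22), the right side of Eq. (26) is at least

$$\big(b_0(\eta)-C_0\eta\big)\left(\int_{\partial'}\zeta+\int_{D_L}|\nabla\zeta|\right)-o(1).\tag{27}$$

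To estimate the bracket, extend $\zeta$ by zero beyond $\partial'$. On $\Sigma\cap\{r\le L\}$ consider the function $\zeta(x)-\zeta(x')$, where $x'$ is the mirror image of $x$. It vanishes on $\partial\Sigma$ and equals $1$ on $\Sigma_L$, by Eq. (25). Its total variation is at most $1+C\epsilon$ times the bracket.

After smooth approximation, almost every level set with value in $(0,1)$ is a surface separating $\partial\Sigma$ from infinity. By the coarea formula the total variation is at least $A$. The bracket is therefore at least $A-o(1)$.

On $\Sigma_L$ we write $b-2HN=2N(2-H)+(b-4N)$ and note that $2-H=O(L^{-3})$. By Eqs. (3), (4), (19) and (25), the left side of Eq. (26) converges as $L\to\infty$, and we obtain

$$4\pi^2\left(4m+2m_0-\frac{4q^2}{r_0}+4q\Psi_0(\eta)\right)\ \ge\ \big(b_0(\eta)-C_0\eta\big)A .$$

Let $\eta\to0$ and write $A=4\pi^2r_A^2$. Since $6m_0-4q^2/r_0=2\kappa r_0^2$, the result is

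$$m-m_0\ \ge\ \frac\kappa2\,\big(r_A^2-r_0^2\big).\tag{28}$$

With $M=\pi m$ and $T_0=\kappa/2\pi$, this is Eq. (7).

*The second law and the conjecture.* The function $\hat m(r)=\frac12(r^3+q^2/r)$ increases for $r>r_e=(q^2/3)^{1/4}$, and $\pi\hat m(r_e)=M_{\rm ext}$. If $r_A>r_e$, we take $r_0=r_A$ in Eq. (28). Otherwise we let $r_0\downarrow r_e$, so that $\kappa\to0$. In both cases $m\ge\hat m(\bar r)$, where $\bar r=\max(r_A,r_e)>0$. Hence

$$G(\bar r)=\frac{2}{\bar r}\big(\hat m(\bar r)-m\big)\le0 .\tag{29}$$

So $G$ has a zero $r_h\ge\bar r$, which proves (ii) and (iii).

In particular, suppose that $\partial\Sigma$ is the horizon of an initial black hole with any charge and pressure, and that no surface of smaller area encloses it. Then the black hole with the final parameters exists and has no less entropy. For small changes of a non-extremal black hole, Eq. (13) turns this into $dM\ge\Phi\,dQ+V\,dP$. This is the energy cost of changing the pressure that was left aside in [10].

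The result also applies when the pressure comes from scalar fields. Take the Lagrangian $\mathcal R-(\partial\phi)^2-2U(\phi)-F_{\mu\nu}F^{\mu\nu}$, and suppose that some smooth function $W(\phi)>0$ satisfies

$$U\ \ge\ 3|\partial W|^2-3W^2 .\tag{30}$$

On a maximal slice, with $w=W(\phi)$,

$$R+6w^2-2|E|^2\ \ge\ |\nabla\phi|^2+6|\partial W|^2\ \ge\ 2\sqrt6\,|\nabla w| .$$

Statements (i)–(iii) therefore hold for all maximal data of this theory that obey our boundary and fall-off conditions. The condition in [20, 21] has $2|\partial W|^2$ in place of $3|\partial W|^2$.

## 5. Violation of the second law and overcharging below the threshold

We now replace $2\sqrt6$ and $2\sqrt2$ in Eq. (5) by constants $c_1,c_2\ge0$. Consider time-symmetric data $g=dr^2/G+r^2\hat g$ with $E=(q/r^2)\nu$, where $w,m,q$ in Eq. (1) are functions of $r$. Here $R=-2(rG)'/r^2$, so the modified condition holds with equality when

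$$m'=r^3ww'+\frac{qq'}{r}+\frac{\sqrt G}{4}\left(c_1r^2|w'|+c_2|q'|\right).\tag{31}$$

Take as background the solution with $w=1$, $r_0=1$ and $q=q_0\le\sqrt3$. Let $\omega(r)$ be a smooth function that decreases from $1$ to $0$ within a compact subinterval of $(1,\infty)$. We solve Eq. (31) with $G(1)=0$ for each of two perturbations, with $\varepsilon>0$ small.

For a wall, $w=1+\varepsilon\omega$ and $q=q_0$. The total mass is given by

$$m-m_0=\varepsilon\int\left[\frac{c_1}{4}r^2\sqrt{G_0}-(r^3-1)\right]|\omega'|\,dr+O(\varepsilon^2).\tag{32}$$

For a charged layer, $w=1$ and $q=q_0-\varepsilon\omega$. Then

$$m-m_0=\varepsilon\int\left[\frac{c_2}{4}\sqrt{G_0}-q_0\left(1-\frac1r\right)\right]|\omega'|\,dr+O(\varepsilon^2).\tag{33}$$

In both cases the data are smooth, and they coincide with a non-extremal torus-like black hole near $r=1$. Moreover $G>0$ for $r>1$, so $r_A=1$.

For $q_0=\sqrt3$ we have $\sqrt{G_0}=\sqrt6\,(r-1)+O((r-1)^2)$. Let $\omega'$ be supported close to $r=1$. The integral in Eq. (32) is then negative if $c_1<2\sqrt6$, and the one in Eq. (33) is negative if $c_2<2\sqrt2$. The background is extremal, so $M<M_{\rm ext}$ and (ii) fails.

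Next keep $\omega$ fixed and take $q_0$ slightly below $\sqrt3$. The relevant integral remains negative. For small $\varepsilon$ we get $M_{\rm ext}<M<M_0$, so a final horizon exists but has $r_h<1=r_A$. Thus (iii) fails, and the proof of the main result is complete.

The Coleman–De Luccia value corresponds to $c_1=4$. Both failures therefore occur for $4\le c_1<2\sqrt6$, where the vacuum is stable.

The coefficient of $|\partial W|^2$ in Eq. (30) is also optimal. Take $W=1+\phi^2/4$ and $U=\gamma W'^2-3W^2$ with $\gamma<3$. Let $\phi=\varepsilon\varphi(r)$, with $\varphi$ compactly supported in $(1,\infty)$. With $w=1$ in the definition of $m(r)$, the constraint is $m'=\frac14r^2(G\phi'^2+2U+6)$. Hence

$$m-m_0=\frac{\varepsilon^2}{4}\int r^2\left(G_0\varphi'^2-\frac{6-\gamma}{2}\varphi^2\right)dr+O(\varepsilon^4).$$

For $q_0=\sqrt3$, the sharp Hardy inequality shows that the infimum of $\int6(r-1)^2\varphi'^2/\int\varphi^2$ is $3/2$, however close to $r=1$ the support is required to lie. Since $(6-\gamma)/2>3/2$, we can arrange $m<m_0$. By continuity, $M<M_{\rm ext}$ for non-extremal $q_0$ close to $\sqrt3$. This example is the known instability of the extremal throat below its Breitenlohner–Freedman bound [29]. Equation (30) is a nonlinear form of that bound.

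Finally, replace the torus by a surface of constant curvature $K$, which adds $K$ to $G$. Equation (31) is unchanged, and the bracket in Eq. (32) becomes $\frac{c_1}{4}r^2\sqrt{G_0}-(r^3-r_0^3)$. An extremal background now has $G_0=(6+K/r_0^2)(r-r_0)^2+\cdots$, so overcharged data exist whenever

$$c_1<\frac{12}{\sqrt{6+K/r_0^2}} .\tag{34}$$

For $K=-1$ the right side exceeds $2\sqrt6$. Walls that can never overcharge a torus-like black hole can therefore overcharge one of higher genus.

## 6. Conclusion

We have treated the torus-like black hole together with finite, non-symmetric distributions of matter, charge and pressure, keeping the full backreaction through the constraints. Under condition (5) we obtained the finite form (7) of the first law, the second law (9), and the existence of a horizon for the final parameters. These statements hold in both the normal and the extended phase space.

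The two phase spaces nevertheless impose different requirements. At fixed pressure it suffices that the charge-to-mass ratio of the matter be at most $\sqrt2$. When the pressure varies, the walls must also have tension at least $\sqrt{3/2}\,\sigma_{\rm CDL}$. Neither constant can be improved, and Eq. (34) shows that the tension threshold depends on the topology. The independence of phase space and topology found for test particles in [9] thus does not extend to these finite configurations.

Like the other tests of the conjecture cited above, our result concerns the conserved quantities and does not determine the time evolution. The data of Section 5 that violate (ii) cannot settle to a torus-like black hole with the same $M$, $Q$ and $P$. We do not claim that they form naked singularities, since the wall or the charge may remain outside as hair. Slices that are not maximal are covered only when they satisfy Eq. (5).
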